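\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\np}{\mathsf p}
\newcommand{\nb}{\mathsf b}
\newcommand{\nt}{\mathsf t}
\newcommand{\nI}{\mathsf i}
\newcommand{\nm}{\mathsf m}

\begin{document}

\title[A strongly minimal theory with no equational expansion]
{Couleurs ind\'el\'ebiles: A strongly minimal theory with no
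equational expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Equationality strengthens stability by requiring that definable sets
  be built from closed sets which obey a local chain condition. The
  published examples of stable non-equational theories are not of
  finite rank, and the proofs that they are non-equational concern one
  fixed language. We construct a strongly minimal theory which is not
  interpretable in any equational theory. In particular, none of its
  expansions is equational. The obstruction is a family of finite
  two-coloured geometries, over which we carry out a Hrushovski
  construction.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a first-order theory. Following Srour, a partitioned
formula $\phi(x;y)$ is an \emph{equation} when no model of $T$
contains an infinite strictly descending chain of finite intersections
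of instances $\phi(x,b)$. One calls $T$ \emph{equational} when each
partitioned formula is equivalent to a Boolean combination of
equations. Equations are stable formulae, and they serve as a
substitute for the closed sets of algebraic geometry. One-based
theories are equational, and so are the theories of algebraically,
separably and differentially closed fields \cite{PS84,Ju00,MPZ20}.

Stable counterexamples are scarce. Hrushovski and Srour \cite{HS89}
found the first one by colouring the free pseudospace \cite{BP00}, and
Martin-Pizarro and Ziegler \cite{MPZ21} extended their method to any
finite number of colours. Sela \cite{Se12} showed that non-abelian
free groups are not equational, a result which M\"uller and Sklinos
\cite{MS17} carried over to free products. None of these theories has
finite rank. Moreover, the arguments are tied to the given language.
The cycles of types of \cite{MPZ21}, for example, close up because two
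tuples have the same type, and a new predicate may tell these tuples
apart. (Junker \cite[Question 3.10]{Ju00} asked whether equationality
passes to reducts. Nothing below depends on the answer.)

Two hopes thus remain. Stability and equationality might agree in
finite rank. Or every stable theory might become equational once the
missing closed sets are named, much as some of Hrushovski's generic
structures are reducts of one-based ones \cite{Ev05}. We show that a
single theory refutes both.

\begin{main}
  There is a strongly minimal theory $T_0$, in a language with one
  relation symbol $R(x;y)$, such that $R$ is not a Boolean combination
  of equations in any expansion of $T_0$. No model of $T_0$ is
  interpretable, even with parameters, in a model of an equational
  theory.
\end{main}

The proof has two parts. In Section \ref{S:towers} we replace cycles
of types by a counting argument in certain finite coloured geometries,
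the \emph{towers}. This argument mentions no language, so it survives
every expansion. Towers are dense on the whole but sparse on small
subsets. In the remaining sections we use this to place infinitely
many of them inside a structure of finite rank.

Several ingredients are borrowed. Lines with exceptional points of the
wrong colour are the idea of Hrushovski and Srour, as presented in
\cite{MPZ21}. Gluing copies along a hypergraph of large girth is a
classical way to produce large chromatic numbers \cite{De54,NR79}. The
collapse is Hrushovski's \cite{Hr93}, see also \cite[Section
10.4]{TZ12}. The closest precedent for our predimension is the
non-submodular one of M\"uller and Tent \cite{MT19}. From them we take
the term in which flags compensate for induced edges, the restriction
to subsets closed under lines, and the shape of the free amalgam. We
depart from their construction by making the compensating term very
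small and controlling it with a second, submodular predimension, and
by amalgamating over an infinite base. No result of these papers is
used in the construction.

\section{Equations and semi-ladders}

We first restate equationality without reference to a language. The
term \emph{semi-ladder} comes from \cite{FPST19}.

\begin{definition}
  A \emph{semi-ladder of length $r$} for a relation $E\subset U\times
  V$ is a sequence $(u_i,v_i)_{1\le i\le r}$ such that $E(u_i,v_j)$
  holds for all $i<j$, whereas $E(u_i,v_i)$ fails for all $i$. The
  \emph{complexity} of a relation is the least $r\ge2$ such that it is
  a Boolean combination of at most $r$ relations, none of which has a
  semi-ladder of length $r$. It is $\infty$ if there is no such $r$.
\end{definition}

The $r$ relations are arbitrary subsets of $U\times V$. Complexity
does not increase when a relation is pulled back along maps $U'\to U$
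and $V'\to V$. By compactness, a formula is an equation exactly when
the lengths of its semi-ladders in models of the theory are bounded
(see \cite[Lemma 2.1]{MPZ21}).

\begin{lemma}\label{L:criterion}
  Let $T$ be complete. Suppose that in some model of $T$ the
  restrictions of $\phi(x;y)$ to finite sets $U\times V$ have
  unbounded complexity. Then $\phi$ is not a Boolean combination of
  equations in any expansion of $T$, and no model of $T$ is
  interpretable with parameters in a model of an equational theory.
\end{lemma}

\begin{proof}
  By completeness, the same finite restrictions occur in every model
  $M$ of $T$, so $\phi$ has infinite complexity in $M$. A Boolean
  combination of equations has finite complexity, which gives the
  first assertion. If $M$ is interpreted in $N$, choosing
  representatives exhibits $\phi$ as a pull-back of some
  $\psi(x';y',c)$ in $N$. If $\psi(x';y',z)$ were a Boolean
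  combination of equations, then $\phi$ would have finite complexity.
\end{proof}

Only the pull-back was used, so the lemma also excludes trace
definability in the sense of Walsberg \cite{Wa21}.

\section{Towers}\label{S:towers}

\begin{definition}
  A \emph{space} has three kinds of elements: \emph{points},
  \emph{blocks} and \emph{tags}. A point may be \emph{incident} with
  (or \emph{lie on}) a block, and a tag may \emph{mark} a point or a
  block. Certain two-element sets of points are \emph{wires}. Each
  wire and each block has a \emph{colour} in $\Z/2\Z$, where $0$ is
  white and $1$ is red. We require:
  \begin{enumerate}[(S1)]
  \item any two distinct points on a common block form a wire;
  \item any three distinct points lie on at most one block.
  \end{enumerate}
\end{definition}

Spaces are structures in a finite relational language. A \emph{regular
  flag} is a pair $(z,b)$, where the wire $z$ lies on the block $b$
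and has the same colour as $b$. A subset $X$ is a \emph{subspace} if
it contains every block with at least three points in $X$. Adding all
such blocks to a set $X$ yields the least subspace $\gen X$ containing
it, and $|\gen X|\le|X|+|X|^3$. An \emph{embedding} is an isomorphism
onto a subspace.

\begin{definition}
  Fix $n\ge2$. A \emph{tower} of width $n$ and height $h$ is a finite
  space without tags, together with a set of ordered pairs of points,
  its \emph{top pairs}. Each top pair is a wire of colour $h$ modulo
  $2$.

  The tower of height $0$ consists of a white wire $\{x,y\}$, with top
  pair $(x,y)$.

  Let $Q$ be a tower of height $h$ with $d$ top pairs. Choose a
  non-empty finite bipartite graph $H$ without $4$-cycles, whose
  classes $I$ and $J$ consist of vertices of degree $d$ and $n$
  respectively. Take disjoint copies $Q^i$ of $Q$ for $i\in I$, and
  match the edges at $i$ with the top pairs of $Q^i$. Each $b\in J$
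  thereby receives pairs $(x_1,y_1),\dots,(x_n,y_n)$ from $n$
  different copies, which we call its \emph{diagonal}. Make $b$ a new
  block of colour $h+1$ with these $2n$ points, and join any two of
  them from different copies by a wire of colour $h+1$. The result is
  a tower of height $h+1$. Its top pairs are the $(x_k,y_l)$ with
  $k\ne l$, for all $b\in J$.
\end{definition}

Since $H$ has no $4$-cycles, two copies meet at most one common new
block. So (S2) holds, and each new top pair comes from a unique block.
The construction also shows:
\begin{enumerate}
\item[(E)] Each point on a block $b$ of a tower is joined to all but
  one of the other points on $b$ by a wire of the colour of $b$.
\end{enumerate}
The graph $H$ can be chosen without cycles of length at most any given
$g$. Indeed, $\Z/d\Z*\Z/n\Z$ is residually finite, so it has a finite
quotient in which no non-trivial reduced word with at most $g$
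syllables vanishes. Take the cosets of the two factors in this
quotient as vertices and its elements as edges.

\begin{prop}\label{P:complex}
  For each $r\ge2$ there is an $n$ such that, in every tower of width
  $n$ and height $r+1$, the relation ``$\{x,y\}$ is a red wire'' has
  complexity greater than $r$.
\end{prop}

\begin{proof}
  By Ramsey's theorem, choose $\ell$ such that each colouring of the
  pairs from an $\ell$-element set with $4^r$ colours has a
  homogeneous set of size $r+1$. Put
  \[\eta_0=1,\qquad \eta_{j+1}=\frac{\eta_j^3}{8\ell^2},\]
  and take $n\ge2\ell/\eta_r$. Suppose that the relation is a Boolean
  combination of $E_1,\dots,E_r$, none of which has a semi-ladder of
  length $r$. Set $\tau(x,y)=\{s\mid E_s(x,y)\}$. The colour of a wire
  $\{x,y\}$ is determined by $\tau(x,y)$.

  Consider a block with diagonal $(x_k,y_k)_{k\le n}$. We claim that
  any $\ell$ indices include some $k<l$ with
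  \begin{equation}\label{E:drop}
    |\tau(x_k,y_l)|<|\tau(x_k,y_k)|.
  \end{equation}
  Colour $k<l$ by $(\tau(x_k,y_k),\tau(x_k,y_l))$ and take a
  homogeneous set of size $r+1$, of colour $(t,t')$. For $s\in
  t'\setminus t$, its first $r$ indices would give a semi-ladder for
  $E_s$. Hence $t'\subset t$. The wires $\{x_k,y_k\}$ and
  $\{x_k,y_l\}$ have different colours, so $t'\neq t$, which proves
  the claim.

  Let $D_j$ consist of the top pairs of all the copies of the tower of
  height $j$ which occur in the construction. For $j\le r$, the blocks
  added at height $j+1$ partition $D_j$ into their diagonals, and they
  partition $D_{j+1}$ into sets of size $n(n-1)$. Call a pair in $D_j$
  \emph{low} if $|\tau|\le r-j$. We show by induction that the
  proportion of low pairs in $D_j$ is at least $\eta_j$.

  This is clear for $j=0$. If it holds for some $j\le r$, then a
  proportion of at least $\eta_j/2$ of the blocks added at height
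  $j+1$ have $e\ge\eta_jn/2\ge\ell$ low pairs in their diagonal. By
  \eqref{E:drop} and double counting, such a block contributes at
  least
  \[\binom e\ell\Big/\binom{e-2}{\ell-2}
  =\frac{e(e-1)}{\ell(\ell-1)}\ge\frac{e^2}{\ell^2}
  \ge\frac{\eta_j^2n^2}{4\ell^2}\]
  low pairs to $D_{j+1}$. This completes the induction. But no pair in
  $D_{r+1}$ can be low, a contradiction.
\end{proof}

The girth played no role so far. We now use it to make small subsets
of a tower sparse.

\begin{definition}
  A linear ordering of a set $X$ of points and blocks of a tower $Q$
  is \emph{admissible} if:
  \begin{enumerate}[(a)]
  \item each block of $X$ contains at most two earlier points;
  \item for each point $u$ of $X$, either $u$ lies on no earlier block
    and is wired to at most one earlier point, or there is a block
    $b(u)$ of $Q$ which contains $u$ and all earlier points wired to
    $u$, such that no other block through $u$ is earlier than $u$.
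  \end{enumerate}
\end{definition}

The block $b(u)$ need not belong to $X$. Restrictions of admissible
orderings to subsets are therefore admissible.

\begin{lemma}\label{L:order}
  Suppose that none of the graphs used to build a tower has a cycle of
  length at most $2r+4$. Given a set $X$ of at most $r$ elements and a
  wire $z$, there is an admissible ordering of $X\cup z$ which begins
  with the two points of $z$.
\end{lemma}

\begin{proof}
  We use induction on the height, the case of height $0$ being
  trivial. Let the tower be built from copies $Q^i$ along $H$. Let
  $I_0$ be the set of copies meeting $X\cup z$. Let $J_0$ be the set
  of new blocks which lie in $X$ or are adjacent in $H$ to at least
  two members of $I_0$. Since $|I_0|\le r+2$, the subgraph of $H$ on
  $I_0\cup J_0$ is a forest.

  Choose a root in each component. One of the roots is to be the copy
  containing $z$ or, if $z$ is a new wire, the new block containing
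  $z$. If $i\in I_0$ has a parent, let $z_i$ be the pair of points of
  $Q^i$ on that block. If $i$ is a root, let $z_i$ be any wire of
  $Q^i$, with $z_i=z$ if $z\subset Q^i$. By induction, order $(X\cap
  Q^i)\cup z_i$ admissibly, beginning with $z_i$.

  List the vertices of the forest with parents before children,
  starting with the root associated to $z$, and replace each copy by
  its ordered set. If $z$ is a new wire, its points lie in the sets
  $z_i$ of two children of that root, and we move them to the front.
  It suffices to show that this list is admissible.

  Old blocks inherit (a). The points preceding a new block and lying
  on it belong to its parent copy, or to $z$ if it is a root, so there
  are at most two. Now let $u$ be a point of the list, in the copy
  $Q^i$. A wire from $u$ to a listed point of another copy lies on a
  block of $J_0$ adjacent to $i$. If that block is a child of $i$,
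  then both the block and the other point come after $u$. Thus only
  the parent of $i$ can contribute earlier blocks or wires from
  outside $Q^i$. If $i$ is a root or $u\notin z_i$, it contributes
  nothing, and $u$ inherits (b). Otherwise, take the parent as $b(u)$.
\end{proof}

\section{A predimension}

Work inside a space $M$. By an \emph{item} we mean an element, an
incidence, a mark, a wire or a regular flag. An item lies in a set if
all the elements it involves do.

Let $X$ be \emph{finite over} $Y$, that is, $Y\subset X$ and
$X\setminus Y$ is finite. An item is \emph{new} if it lies in $X$ but
not in $Y$. Write $\np$, $\nb$, $\nt$, $\nI$ and $\nm$ for the numbers
of new points, blocks, tags, incidences and marks. For a wire
$z\subset X$, let $\sigma_z$ be the number of new regular flags
$(z,b)$, minus $1$ if $z$ is new. Fix $L=1000$ and set
\begin{align*}
  \eps(X/Y)&=6\np+11\nb-4\nI,\\
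  \delta(X/Y)&=L(5\np+10\nb-4\nI)+\nt-\nm+\sum_z\sigma_z.
\end{align*}
The first expression has a value in $\Z\cup\{-\infty\}$. So has the
second, provided that $\nI$ and $\sum_z\sigma_z^+$ are finite, where
$a^+=\max(a,0)$. Both are additive along chains, term by term. We omit
$Y$ when it is empty, so $\delta(X/Y)=\delta(X)-\delta(Y)$ for finite
$X$. For any finite set $X$, we abbreviate $\eps(X\cup Y/Y)$ to
$\eps(X/Y)$.

\begin{definition}
  A set $A$ is \emph{closed} in $M$, written $A\sqsubseteq M$, if
  $\eps(X/A)\ge0$ for all finite $X\subset M$.
\end{definition}

If $A\subset B$ and $X$ is disjoint from $B$, then
$\eps(X/B)\le\eps(X/A)$. It follows as usual that $\sqsubseteq$ is
transitive, that $A\sqsubseteq M$ implies $A\cap X\sqsubseteq X$, and
that $A\sqsubseteq M$ holds exactly when $\eps(W)\ge\eps(W\cap A)$ for
all finite $W$.

Let $A$ be closed. Since $11<3\cdot 4$, it is a subspace. Since
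$6<2\cdot4$, \emph{a point outside $A$ lies on at most one block of
  $A$}. Adding a block with at least three points in a set lowers
$\eps$. Hence, for finite $X$, the subspace $\gen{A\cup X}$ is finite
over $A$, with finitely many new incidences.

The next lemma bounds the positive part of $\delta$.

\begin{lemma}\label{L:overlap}
  Let $A\sqsubseteq M$ and let $\B$ be a finite set of blocks outside
  $A$. For a wire $z\not\subset A$, let $n_z$ be the number of blocks
  in $A\cup\B$ through $z$. Then $\sum_z(n_z-1)^+\le78|\B|$.
\end{lemma}

\begin{proof}
  The sum vanishes if $\B$ is empty. Otherwise, let $U$ be the set of
  points outside $A$ which lie on at least two blocks of $A\cup\B$.
  For finite $U_0\subset U$, let $j\ge2|U_0|$ be the number of
  incidences between $U_0$ and $A\cup\B$. Then
  \[0\le\eps(U_0\cup\B/A)\le6|U_0|+11|\B|-4j\le11|\B|-j.\]
  So some $b\in\B$ has at most $11$ points in $U$. It has at most two
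  points in $A$. A wire on $b$ which lies on another block of
  $A\cup\B$ is contained in $U\cup A$, so there are at most
  $\binom{13}2=78$ of them. Remove $b$ from $\B$ and use induction.
\end{proof}

\begin{cor}\label{C:estimate}
  Let $A\sqsubseteq M$ and let $A\subset Y\subset X$ be subspaces with
  $X$ finite over $A$. Then the terms of $\delta(X/Y)$ satisfy
  $\sum_z\sigma_z^+\le79\,\nI<\infty$. In particular, $\delta(X/Y)$ is
  defined.
\end{cor}

\begin{proof}
  Let $\B$ be the set of blocks of $X\setminus A$ which occur in a new
  incidence, so $|\B|\le\nI$. If $z\not\subset Y$, each block of $X$
  through $z$ lies in $A\cup\B$, so $\sigma_z\le n_z-1$. If $z\subset
  Y$, a new flag $(z,b)$ has $b\in\B\setminus Y$, and $z$ is the only
  wire of $Y$ on $b$, because $Y$ is a subspace. The total is at most
  $78|\B|+|\B|$.
\end{proof}

\begin{lemma}\label{L:closed}
  Let $A\sqsubseteq M$ and let $Y$ be a subspace finite over $A$. If
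  $\delta(X/Y)\ge0$ for all subspaces $X$ finite over $Y$, then
  $Y\sqsubseteq M$.
\end{lemma}

\begin{proof}
  Otherwise $\eps(X/Y)<0$ for some $X$ finite over $Y$. Discard the
  new tags and pass to $\gen X$, which does not increase $\eps$. Now
  $4\nI>6\np+11\nb\ge\frac{11}{10}(5\np+10\nb)$, so Corollary
  \ref{C:estimate} yields
  \[\delta(X/Y)\le L\Bigl(\frac{40}{11}-4\Bigr)\nI+79\,\nI<0.\qedhere\]
\end{proof}

\begin{definition}
  Two subspaces $X$ and $Y$ are \emph{free} (over $Z=X\cap Y$) if
  $X\cup Y$ is a subspace, there are no incidences or marks between
  $X\setminus Z$ and $Y\setminus Z$, and each wire between these two
  sets lies on a block of $Z$ of its own colour.
\end{definition}

Submodularity of $\delta$ holds as soon as one of the two sides is
closed.

\begin{prop}\label{P:submod}
  Let $Y\sqsubseteq M$ and let $X$ be a subspace with $X\setminus Y$
  finite. Then
  \[\delta(\gen{X\cup Y}/Y)\le\delta(X/X\cap Y).\]
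  If the right-hand side is finite, equality holds if and only if $X$
  and $Y$ are free.
\end{prop}

\begin{proof}
  Put $W=\gen{X\cup Y}$ and $Z=X\cap Y$. Both sides are defined, since
  $Z\sqsubseteq X$. Call an item of $W$ \emph{mixed} if it lies
  neither in $X$ nor in $Y$. The left-hand side is the right-hand side
  plus the contribution of the mixed items, which we now estimate.

  Call a block \emph{affected} if it occurs in a mixed incidence, and
  let $a$ be the finite number of such blocks. An affected block in
  $X\cup Y$ contributes at most $-4L$ through its mixed incidences. A
  block of $W$ outside $X\cup Y$ has at least three incidences in $W$,
  all mixed, and contributes with them at most $10L-12L$. So mixed
  elements and incidences contribute at most $-2La$.

  Let $(z,b)$ be a mixed regular flag whose wire is not mixed, say
  $z\subset X$. Then $b\notin X$, so $z$ is the only wire of $X$ on
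  $b$. Moreover $b$ is affected, for either $b\notin Y$, or else $z$
  has a point outside $Y$. The case $z\subset Y$ is symmetric. There
  are thus at most $2a$ such flags.

  A mixed wire $z$ has a point in $X\setminus Y$ and a point in
  $Y\setminus X$. Every block of $W\setminus Y$ through $z$ is
  therefore affected. Apply Lemma \ref{L:overlap} to $Y$ and the
  affected blocks outside $Y$. It shows that the sum of $\sigma_z^+$
  over the mixed wires is at most $78a$.

  Altogether, the mixed items contribute at most $(80-2L)a-e$, where
  $e$ counts the mixed marks and the mixed wires which occur in no
  regular flag of $W$. This proves the inequality. Equality forces
  $a=e=0$, which says that $X$ and $Y$ are free. Conversely, if they
  are free, then each mixed wire lies on exactly one block of $W$, and
  the mixed items contribute $0$.
\end{proof}

\begin{definition}
  A set $A$ is \emph{strong} in $M$, written $A\le M$, if
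  $A\sqsubseteq M$ and $\delta(X/A)\ge0$ for all subspaces $X$ finite
  over $A$.
\end{definition}

\begin{lemma}\label{L:finite}
  A closed set $A$ is strong if and only if $\delta(W)\ge\delta(W\cap
  A)$ for all finite subspaces $W$.
\end{lemma}

\begin{proof}
  One direction follows from Proposition \ref{P:submod}. For the
  other, suppose that $\delta(X/A)<0$. Let $W\subset X$ be a finite
  subspace containing $X\setminus A$ and the finitely many elements of
  $X$ incident with a member of $X\setminus A$. Then $W$ contains all
  new elements, all new incidences and all wires with $\sigma_z>0$.
  For $z\subset W$, the value of $\sigma_z$ is the same in
  $\delta(W/W\cap A)$ as in $\delta(X/A)$. If $W$ is large enough to
  include sufficiently many negative terms, then $\delta(W/W\cap
  A)<0$.
\end{proof}

Hence $\le$ is transitive, and $A\le M$ implies $A\cap X\le X$ for
every subspace $X$. Furthermore, $A\le M$ is expressed by a set of
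sentences with a predicate for $A$.

For $A\le M$ and finite $X$, let $d(X/A)$ be the least value of
$\delta(Y/A)$, where $Y\supset X$ ranges over the subspaces finite
over $A$. By Lemma \ref{L:closed}, any $Y$ attaining the minimum is
strong in $M$. We call it a \emph{hull} of $X$ over $A$. In
particular, a subspace $Y$ finite over $A$ with $\delta(Y/A)=0$ is
strong.

\section{Free amalgams and good pairs}

\begin{lemma}\label{L:free}\leavevmode
  \begin{enumerate}
  \item Let $X$ and $Y$ be spaces whose intersection $Z$ is a subspace
    of both, with $Z\sqsubseteq X$. There is a unique space
    $Y\otimes_ZX$ on $X\cup Y$ in which $X$ and $Y$ are free
    subspaces.
  \item Let $X$ and $Y$ be free over $Z$, with $Z\le X$. Then $Y\le
    X\cup Y$. The map $X'\mapsto X'\cup Y$ is a bijection from the
    subspaces between $Z$ and $X$ to those between $Y$ and $X\cup Y$.
    If $X'$ is finite over $Z$, then $\delta(X'\cup
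    Y/Y)=\delta(X'/Z)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) We have no choice but to join points $u\in X\setminus Z$ and
  $y\in Y\setminus Z$ exactly when they lie on a common block of $Z$,
  and to give the wire the colour of that block. This is well defined,
  since $u$ lies on at most one block of $Z$, and (S1) holds. A block
  of $X\setminus Z$ has all its points in $X$ and at most two in $Z$,
  and symmetrically. So $X$ and $Y$ are subspaces.

  Suppose that two blocks share three points. If both blocks belong to
  $Z$, these points lie in $Y$. If one of the blocks belongs to
  $X\setminus Z$, the points lie in $X$, and hence so does the other
  block. The same holds for $Y\setminus Z$. Each case contradicts (S2)
  in $X$ or in $Y$.

  (2) There are no incidences between $X\setminus Z$ and $Y\setminus
  Z$. This gives both $Y\sqsubseteq X\cup Y$ and the bijection. Each
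  $X'$ is again free from $Y$, so the rest follows from Proposition
  \ref{P:submod}.
\end{proof}

Let $Y\le Y\cup V$, with $V$ finite and disjoint from $Y$. The
\emph{support} of $V$ in $Y$ consists of those $y\in Y$ which are
related to a member of $V$ by an incidence, by a mark, or by a wire
lying on no block of $Y$ of its own colour. The \emph{base} of $V$
over $Y$ is the subspace generated by the support.

\begin{lemma}\label{L:base}
  The size of the base is bounded by a function of $|V|$. For a
  subspace $Z$ of $Y$, the set $Z\cup V$ is a subspace free from $Y$
  if and only if $Z$ contains the base. In that case, $V$ has the same
  base over $Z$ as over $Y$.
\end{lemma}

\begin{proof}
  Each element of the support occurs in a new incidence, in a new mark
  or in a wire with $\sigma_z=-1$. Closedness gives $4\nI\le11|V|$.
  Since $\delta(Y\cup V/Y)\ge0$, Corollary \ref{C:estimate} bounds the
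  number of items of the other two kinds by $10L|V|+79\,\nI$.

  The remaining assertions follow from the definitions, because every
  block of $Y$ through a point of $V$ belongs to the support.
\end{proof}

\begin{definition}
  An extension $Y\le X$ is \emph{primitive} if $X\ne Y$ is finite over
  $Y$, if $\delta(X/Y)=0$, and if $\delta(X'/Y)>0$ for all subspaces
  $X'$ strictly between $Y$ and $X$. A primitive extension $A\le B$ of
  finite spaces is a \emph{good pair} if $A$ is the base of
  $B\setminus A$ over $A$.
\end{definition}

By Lemmas \ref{L:free} and \ref{L:base}, the primitive extensions of a
space $Y$ are exactly the amalgams $Y\otimes_AB$, where $(A,B)$ is a
good pair and $A$ is embedded in $Y$. For each $k$ there are, up to
isomorphism, only finitely many good pairs with $|B\setminus A|\le k$.
If $Y\le M$ and $\delta(X/Y)=0$ for a subspace $X$, then $X$ is
reached from $Y$ by finitely many primitive extensions, each strong in
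$M$.

Given an embedding of $B$ into $M$, we identify $A$ with its image and
call the image $V$ of $B\setminus A$ a \emph{copy} over $A$. Recall
that $A\cup V$ is then a subspace. A \emph{family} for $(A,B)$ is a
set of pairwise disjoint copies, given by embeddings which agree on
$A$.

\begin{lemma}\label{L:dichotomy}
  Let $Y\le M$ and let $V$ be a copy over $A\subset Y$. Then either
  $V\subset Y$, or $V$ is disjoint from $Y$ and $Y\cup
  V=Y\otimes_A(A\cup V)$ is a primitive extension of $Y$, with base
  $A$, which is strong in $M$.
\end{lemma}

\begin{proof}
  Put $B=A\cup V$ and $Z=B\cap Y$. By Proposition \ref{P:submod},
  \[0\le\delta(\gen{B\cup Y}/Y)\le\delta(B/Z)=-\delta(Z/A)\le0.\]
  So $Z=B$ or $Z=A$. In the second case, equality shows that $B$ and
  $Y$ are free.
\end{proof}

\section{The collapse}

For each $r\ge2$, choose a tower as in Proposition \ref{P:complex},
built from graphs without cycles of length at most $2r+4$. For each of
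its points, add $5L+1$ tags which mark this point and nothing else.
Call the resulting space $Q_r$. Let $P$ be the disjoint union of all
the $Q_r$, with no relations between different ones, and put
$P_r=Q_2\cup\dots\cup Q_r$.

\begin{lemma}\label{L:local}
  If $W\subset P\setminus P_r$ has at most $r$ elements, then
  $\eps(W)\ge0$. If $W$ is moreover a subspace, then
  $\delta(W)\ge|W|/(5L+2)$.
\end{lemma}

\begin{proof}
  We may assume that $W$ lies in a single $Q_{r'}$, with $r'>r$. Let
  $W_0$ be the set of points and blocks of $W$. Order it admissibly,
  by Lemma \ref{L:order}, and add its elements one at a time. A block
  brings at most two incidences and a point at most one, so
  $\eps(W)\ge0$.

  Let $W$ be a subspace. A block raises $\delta$ by at least $2L$. If
  a point $u$ lies on an earlier block, then all its wires to earlier
  points lie on that block. By (E), all but at most one of them are
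  compensated by a regular flag, so $u$ raises $\delta$ by at least
  $L-1$. If $u$ lies on no earlier block, it is wired to at most one
  earlier point. Indeed, a block $b(u)$ as in (b) either comes later,
  and then (a) applies, or lies outside $W$, and then it has at most
  two points in $W$. So $u$ raises $\delta$ by at least $5L-1$.

  Thus $\delta(W_0)\ge|W_0|$. At most $(5L+1)|W_0|$ tags of $W$ mark a
  point of $W$. These contribute $0$, and the other tags contribute
  $1$ each.
\end{proof}

From now on we name the elements of $P$ by constants. Let $\K$ be the
class of spaces which contain $P$ as a strong subspace.

\begin{lemma}\label{L:K}
  The class $\K$ is elementary.
\end{lemma}

\begin{proof}
  To the axioms of spaces and the diagram of $P$, add for each $r$ the
  following two statements: $\eps(X/P_r)\ge0$ for all sets $X$ of size
  at most $r$, and $\delta(W)\ge\delta(W\cap P_r)$ for all subspaces
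  $W$ of size at most $r$. Letting $r$ grow, these axioms imply $P\le
  M$, by Lemma \ref{L:finite}. Conversely, if $P\le M$, then Lemma
  \ref{L:local} gives
  \begin{gather*}
    \eps(X/P_r)\ge\eps((X\cap P)\setminus P_r)
    +\eps(X\setminus P/P)\ge0,\\
    \delta(W)\ge\delta(W\cap P)
    =\delta(W\cap P_r)+\delta((W\cap P)\setminus P_r)
    \ge\delta(W\cap P_r).\qedhere
  \end{gather*}
\end{proof}

Call a subspace $Y$ of $M\in\K$ \emph{small} if it is finite over $P$
and strong in $M$. Small subspaces are countable, and every finite set
lies in one.

\begin{prop}\label{P:bound}
  For each good pair $(A,B)$ there is a number $g(A,B)$ such that:
  \begin{enumerate}
  \item every family for $(A,B)$ in $P$ has at most $g(A,B)$ members;
  \item if $N\in\K$ and $P\subset M\le N$, then a family for $(A,B)$
    in $N$ with $A\not\subset M$ has at most $g(A,B)$ members which
    meet $M$.
  \end{enumerate}
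\end{prop}

\begin{proof}
  (1) Otherwise, some elementary extension $P^*$ of $P$ contains an
  uncountable family over some $A$. By Lemma \ref{L:K}, we have
  $P^*\in\K$. Choose a small $Y\supset A$ and members
  $V_1,V_2,\dots$ disjoint from $Y$. By Lemma \ref{L:dichotomy}, each
  $Y_j=Y\cup V_1\cup\dots\cup V_j$ is small, with
  $\delta(Y_j/P)=\delta(Y/P)$. On the other hand, there are no
  relations between $P$ and $P^*\setminus P$, and the inequality of
  Lemma \ref{L:local} transfers to all finite subspaces of
  $P^*\setminus P$. Hence $\delta(Y_j/P)=\delta(Y_j\setminus P)\ge
  j/(5L+2)$, which is impossible for large $j$.

  (2) The conditions on $N$ and $M$ are elementary. If there is no
  bound, compactness yields such a pair and an uncountable family over
  some $A\not\subset M$, all of whose members meet $M$. Let $X$ be a
  hull of $A$ over $M$ in $N$. Choose a small $Z\le M$ which contains
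  $A\cap M$ and the base of $X\setminus M$ over $M$, and put
  $Y=Z\cup(X\setminus M)$. Then $Y$ and $M$ are free over $Z$, so
  $Y\le X\le N$ by Lemma \ref{L:free}. Note that $Y$ is countable and
  contains $A$.

  Take a member $V$ disjoint from $Y$. It meets $X$, so Lemma
  \ref{L:dichotomy} gives $V\subset X$, and therefore $V\subset
  M\setminus Z$. The same lemma shows that $A$ is the base of $V$ over
  $Y$. But $Y$ and $M$ are free over $Z$, so the support of $V$ in $Y$
  lies in $Z$. Thus $A\subset Z\subset M$, a contradiction.
\end{proof}

Choose $g$ to depend only on the isomorphism type of the pair, and put
\[\mu(A,B)=2g(A,B)+10L.\]
Let $\K_\mu$ consist of those members of $\K$ in which every family
for a good pair $(A,B)$ has at most $\mu(A,B)$ members. This class is
elementary and contains $P$. It is closed under subspaces containing
$P$ and under unions of chains of subspaces.

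\begin{lemma}\label{L:obstruction}
  Let $M\in\K_\mu$ and let $N=M\cup V$ be a primitive extension of
  $M$. Then $N\in\K$. If a family for $(A,B)$ in $N$ has more than
  $\mu(A,B)$ members, then one of them is contained in $V$. If
  moreover $A\subset M$, then this member is $V$, and $A$ is the base
  of $V$ over $M$.
\end{lemma}

\begin{proof}
  Transitivity gives $N\in\K$. If $A\not\subset M$, apply Proposition
  \ref{P:bound}(2). If $A\subset M$, some member $V'$ is not contained
  in $M$, because $M\in\K_\mu$. By Lemma \ref{L:dichotomy}, the set
  $M\cup V'$ is a primitive extension of $M$ with base $A$. So $V'=V$.
\end{proof}

\begin{prop}\label{P:T}
  The members of $\K_\mu$ which have no primitive extension in
  $\K_\mu$ form a non-empty elementary class.
\end{prop}

\begin{proof}
  Fix a good pair $(A,B)$. The amalgam $M\otimes_AB$ adds finitely
  many elements to $M$, and it is definable in $M$, uniformly in the
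  embedding of $A$. By Lemma \ref{L:obstruction}, it can fail to lie
  in $\K_\mu$ only on account of a good pair $(A',B')$ with
  $|B'\setminus A'|\le|B\setminus A|$. There are finitely many of
  these. So, for $M\in\K_\mu$, a single sentence says that
  $M\otimes_AB\notin\K_\mu$ for all embeddings of $A$.

  To find a member of the class, build a chain $P=M_0\le M_1\le\dotsb$
  of countable spaces in $\K_\mu$. At step $j$, consider a good pair
  $(A,B)$ with an embedding of $A$ into $M_j$. Put
  $M_{j+1}=M_j\otimes_AB$ if this lies in $\K_\mu$, and $M_{j+1}=M_j$
  otherwise. Arrange that each such task is considered infinitely
  often, and let $M$ be the union. If $M\otimes_AB$ were in $\K_\mu$,
  so would be its subspaces $M_j\otimes_AB$. The task would then
  succeed infinitely often and produce an infinite family in $M$,
  which is absurd.
\end{proof}

Let $T$ be the theory of this class.

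\begin{prop}\label{P:rich}
  Let $Y$ be small in $M\models T$ and let $X\in\K_\mu$ be a primitive
  extension of $Y$. Then $X$ is isomorphic over $Y$ to a small
  subspace of $M$.
\end{prop}

\begin{proof}
  Put $V=X\setminus Y$ and $N=M\otimes_YX$. By Lemma \ref{L:free},
  both $M$ and $X$ are strong in $N$, and $N$ is primitive over $M$.
  So $N$ contains a family for some good pair $(A,B)$ with more than
  $\mu(A,B)$ members. Each member meets $M$ or $X$. Since $\mu\ge2g$,
  Proposition \ref{P:bound}(2) shows that $A\subset M$ or $A\subset
  X$.

  Suppose that $A\subset X$. As $X\in\K_\mu$, some member $V'$ is not
  contained in $X$. By Lemma \ref{L:dichotomy}, it lies in $M\setminus
  Y$ and has base $A$ over $X$. Since $M$ and $X$ are free over $Y$,
  this forces $A\subset Y$.

  Thus $A\subset M$ in either case. By Lemma \ref{L:obstruction}, the
  set $V$ is a member of the family and $A$ is its base, so $A\subset
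  Y$ and $X=Y\otimes_A(A\cup V)$. The other members lie in $M$. They
  do not all lie in $Y$, since $X\in\K_\mu$. By Lemma
  \ref{L:dichotomy}, there is a member $V'\subset M$ such that $Y\cup
  V'=Y\otimes_A(A\cup V')$ is strong in $M$. This subspace is
  isomorphic to $X$ over $Y$.
\end{proof}

\section{The strongly minimal set}

\begin{lemma}\label{L:tags}
  Let $Y$ be small in $M\models T$.
  \begin{enumerate}
  \item Only countably many $x\in M$ satisfy $d(x/Y)=0$.
  \item If $s$ is a tag with $d(s/Y)>0$, then $Y\cup\{s\}$ is small
    and $s$ marks no element of $Y$.
  \item If $d(x/Y)>0$, there is a tag $s$ with $d(s/Y)>0$ and
    $d(x/Y\cup\{s\})<d(x/Y)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) Fix a good pair $(A,B)$ and an embedding of $A$ into $Y$. If $V$
  is a copy disjoint from $Y$, then $Y\cup V$ is strong, by Lemma
  \ref{L:dichotomy}. Applying that lemma to $Y\cup V$, we see that any
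  two such copies are equal or disjoint. There are thus at most
  $\mu(A,B)$ of them. Hence each small subspace has only countably
  many primitive extensions in $M$. Every $x$ with $d(x/Y)=0$ is
  reached by finitely many such steps.

  (2) We have $0<d(s/Y)\le\delta(Y\cup\{s\}/Y)\le1$. So $Y\cup\{s\}$
  is a hull, and there is no new mark.

  (3) If $x$ is a tag, take $s=x$. Otherwise, consider the good pair
  which adds to $\{x\}$ a single tag $s_0$ marking $x$. The
  corresponding primitive extension $M\cup\{s_0\}$ is not in $\K_\mu$.
  By Lemma \ref{L:obstruction}, an offending family has $\{s_0\}$ as a
  member. Its base therefore lies in $M$, and equals $\{x\}$. The
  other members provide a set $F$ of $10L$ tags of $M$ which mark $x$.

  Suppose that $d(s/Y)=0$ for all $s\in F$. By Proposition
  \ref{P:submod}, their hulls generate a subspace $Y_1$ with
  $\delta(Y_1/Y)=0$. It is strong and does not contain $x$. The same
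  proposition gives
  \[\delta(\gen{Y_1\cup\{x\}}/Y_1)\le\delta(F\cup\{x\}/F)
  \le10L-10L=0,\]
  which contradicts $d(x/Y)>0$. So $d(s/Y)>0$ for some $s\in F$.

  Let $X$ be a hull of $x$ over $Y$. As $s$ marks $x$, we have
  $\delta(X\cup\{s\}/Y)\le\delta(X/Y)$. Therefore
  $d(x/Y\cup\{s\})\le d(x/Y)-1$.
\end{proof}

\begin{prop}\label{P:sm}
  The theory $T$ is complete, and the tags form a strongly minimal
  set.
\end{prop}

\begin{proof}
  Let $M$ and $M'$ be $\aleph_1$-saturated models of $T$. We claim
  that the isomorphisms over $P$ between small subspaces of $M$ and of
  $M'$ form a back-and-forth system. The identity of $P$ is one of
  them. Given such a map $f\colon Y\to Y'$ and $x\in M$, we extend $f$
  to $x$ by induction on $d(x/Y)$.

  If $d(x/Y)=0$, a hull of $x$ is reached by finitely many primitive
  extensions. They all lie in $\K_\mu$, so we apply Proposition
  \ref{P:rich} repeatedly in $M'$.

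  If $d(x/Y)>0$, take $s$ as in Lemma \ref{L:tags}(3). The space $P$
  has infinitely many tags, so $M'$ has uncountably many. By Lemma
  \ref{L:tags}(1), one of them, say $s'$, has $d(s'/Y')>0$. By Lemma
  \ref{L:tags}(2), sending $s$ to $s'$ extends $f$ within the system.
  Now the induction hypothesis applies. The other direction is
  symmetric, so the claim holds and $T$ is complete.

  In particular, all tags $s$ with $d(s/Y)>0$ have the same type over
  a small $Y$. Any definable set of tags is defined over some small
  $Y$. By Lemma \ref{L:tags}(1), this set or its complement among the
  tags is countable, and hence finite by saturation.
\end{proof}

Let $M$ be an $\aleph_1$-saturated model of $T$ and let $S$ be its set
of tags. For tuples $x$ and $y$ of $5L+1$ tags each, let $R(x;y)$ say
that there is a red wire $\{u,v\}$ such that all entries of $x$ mark
$u$ and all entries of $y$ mark $v$. Let $T_0$ be the theory of
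$(S,R)$.

\begin{theorem}\label{T:main}
  The theory $T_0$ is strongly minimal. The relation $R(x;y)$ is not a
  Boolean combination of equations in any expansion of $T_0$, and no
  model of $T_0$ is interpretable with parameters in a model of an
  equational theory.
\end{theorem}

\begin{proof}
  The structure $(S,R)$ is definable in $M$, so it is
  $\aleph_1$-saturated and, by Proposition \ref{P:sm}, strongly
  minimal.

  For a point $u$ of $P$, let $s_u$ enumerate its $5L+1$ tags in $P$.
  No other point $u'$ of $M$ is marked by all of them. This is clear
  for $u'\in P$. For $u'\notin P$, Proposition \ref{P:submod} would
  give
  \[\delta(\gen{P\cup\{u'\}}/P)\le5L-(5L+1)<0,\]
  although $P$ is strong. Hence, for points $u$ and $v$ of $P$, the
  relation $R(s_u;s_v)$ holds exactly when $\{u,v\}$ is a red wire.

  By Proposition \ref{P:complex}, the restriction of $R$ to the
  finitely many tuples $s_u$ with $u$ a point of $Q_r$ has complexity
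  greater than $r$. Lemma \ref{L:criterion} concludes the proof.
\end{proof}

Recall that a class of graphs has \emph{bounded ladder index} if there
is a bound on the length of the sequences $(u_i,v_i)$ in its members
for which $u_i$ is adjacent to $v_j$ exactly when $i<j$. The theorem
has the following finite counterpart.

\begin{cor}
  There is a class of finite graphs of bounded ladder index whose edge
  relations are not Boolean combinations of boundedly many relations
  with semi-ladders of bounded length.
\end{cor}

\begin{proof}
  Take the graphs of red wires of the spaces $Q_r$. Their complexity
  is unbounded, and they are all pull-backs of the stable formula $R$.
\end{proof}

Our argument depends on having the towers inside the model, and we do
not know whether it can be adapted to the natural non-equational
theories.

\begin{question}
  Is a non-abelian free group interpretable in an equational theory?
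\end{question}

\end{document}
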